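\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}{Algorithm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\tr}{tr}

\title{Sampling Random Spanning Trees\\ Exactly in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that samples a spanning tree of an undirected graph with arbitrary positive weights, with probability \emph{exactly} proportional to the product of its edge weights, in expected time $O(\min\{m\log^3 n,\ m+n\log^7 n\})$. The bound is $O(m)$, and hence optimal, when $m\ge n\log^7 n$. The fastest previous sampler takes $O(m\log^2 n)$ time and has inverse polynomial error in total variation (Anari et al.\ '21). The fastest previous exact sampler for graphs of weight ratio $\beta$ takes $m^{1+o(1)}\beta^{o(1)}$ time (Schild '18).

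Our algorithm almost always returns the endpoint of an up-down walk on spanning trees. With small probability it runs a second procedure, which cancels the error of the walk. This procedure uses an unbiased estimator for the transition density of the walk between two given trees. We build the estimator from a new spectral inequality, which shows that the slow modes of the walk are captured by a small, explicit family of determinants.
\end{abstract}

\section{Introduction}

Kirchhoff's matrix-tree theorem expresses the total weight of the spanning trees of a graph as a determinant. Through it, random spanning trees are tied to electrical networks and random walks~\cite{LP16}. They are also a tool in algorithm design, for instance in rounding relaxations of the traveling salesman problem~\cite{AGMOS10} and in constructing sparsifiers~\cite{GRV09}.

The sampling problem is as follows. We are given a connected graph with $n$ vertices, $m$ edges and positive weights $w$, and must output a spanning tree $T$ with probability $\pi(T)\propto\prod_{e\in T}w_e$. A sampler is \emph{exact} if its output has law $\pi$, and has \emph{error} $\delta$ if its law is within $\delta$ of $\pi$ in total variation.

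We give an exact sampler with expected running time $O(\min\{m\log^3 n,\ m+n\log^7 n\})$. To our knowledge, no exact sampler running in time $m\log^{O(1)}n$ was known, even for unweighted graphs. For $m\gg n\log^5 n$ our algorithm is also faster than the known approximate samplers.

\paragraph{Markov Chains and Exact Sampling.}
The fastest approximate samplers run a Markov chain. If the output law $\mu$ of a chain satisfies $(1-\eta)\mu\le\pi$, then an exact sample can be had by running the chain with probability $1-\eta$, and otherwise sampling from $(\pi-(1-\eta)\mu)/\eta$. The difficulty is in the second branch. The number $\mu(T)$ is a sum over exponentially many trajectories, while a nearly linear number of steps makes $\eta$ only slightly smaller than inverse polynomial. We do not compute $\mu(T)$. We show that it has an unbiased estimator that is both tightly bounded and cheap, and that this is enough.

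\subsection{Prior Work}

The early algorithms were exact. Those based on determinants take $O(n^\omega)$ arithmetic operations~\cite{CMN96}. Those based on random walks, due to Aldous, Broder and Wilson~\cite{Ald90,Bro89,Wil96}, take $O(mn)$ expected time on unweighted graphs and can be much slower on weighted ones. Kelner and Madry~\cite{KM09} and Madry, Straszak and Tarnawski~\cite{MST15} accelerated the walks using Laplacian solvers.

Durfee, Kyng, Peebles, Rao and Sachdeva~\cite{DKPRS17} broke the $n^\omega$ bound for general weights. Using approximate Schur complements, they obtained error $\delta$ in time $\widetilde O((n^{4/3}m^{1/2}+n^2)\log^4(1/\delta))$. Durfee, Peebles, Peng and Rao~\cite{DPPR17} obtained $\widetilde O(n^2\delta^{-2})$. Schild~\cite{Sch18} then gave an exact sampler running in time $m^{1+o(1)}\beta^{o(1)}$, where $\beta$ is the ratio of the largest weight to the smallest. He also gave an approximate sampler for arbitrary weights running in time $m^{1+o(1)}\delta^{-o(1)}$.

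The current record comes from the up-down walk, which adds an edge and removes one from the resulting cycle. Building on~\cite{ALOV19,CGM19}, Anari, Liu, Oveis Gharan, Vinzant and Vuong~\cite{ALOVV21} obtained error $\delta$ in time $O(m\log n\log(n/\delta))$. Anari, Liu and Vuong~\cite{ALV22} showed that, given overestimates of the edge marginals, $\widetilde O(n)$ steps suffice. This yields approximate samples in $\widetilde O(n)$ time each, after $\widetilde O(m)$ preprocessing. The walk we use is theirs with the parallel copies of each edge identified, a form that also appears in~\cite{HTS26}.

G\"obel, Liu, Manurangsi and Pappik~\cite{GLMP24} use the two-branch scheme above to turn rapidly mixing chains into exact samplers. They compute the correction by brute force, so the chain must be run until its error is exponentially small. For spanning trees this costs a polynomial factor.

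\section{Our Results}

We work in the real RAM. Arithmetic, comparisons, square roots and uniform samples from $[0,1]$ take unit time, as do $\lfloor x\rfloor$ and $\lfloor\log_2x\rfloor$ for polynomially bounded $x$. Memory is unbounded. We make no claim about bit complexity.

\subsection{Random Spanning Trees}

\begin{theorem}\label{thm:main}
Given a connected simple graph with $n\ge2$ vertices, $m$ edges and arbitrary positive weights, \textsc{SampleTree} (Algorithm~\ref{alg:main}) outputs a spanning tree with law exactly $\pi$. Its expected running time is
\[
O\big(m+\min\{m,\ n\log^4 n\}\cdot\log^3 n\big).
\]
\end{theorem}

Any sampler needs $\Omega(m)$ time, since an edge it has not read may be heavy enough to belong to almost every tree. So the theorem is optimal for $m\ge n\log^7 n$. We do not reach $O(m)$ for sparser graphs, and that question remains open. For $m=O(n)$ our exact bound exceeds the approximate bound of~\cite{ALOVV21} by a factor of $\log n$. The constants in our proof are very large.

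Section~\ref{sec:alg} derives Theorem~\ref{thm:main} from the three results below.

\subsection{The Spectrum of the Up-Down Walk}

Let $\ell_e$ be the probability that $e$ belongs to a tree drawn from $\pi$. We call numbers $q_e\in[\ell_e,1]$ \emph{overestimates}, and write $Q=\sum_eq_e$. They define the following walk $P$ on spanning trees. From $T$, pick an edge $e$ with probability $q_e/Q$. If $e\in T$, stay at $T$. Otherwise add $e$, and remove an edge $e'$ of the resulting cycle, chosen with probability proportional to $q_{e'}/w_{e'}$.

\begin{theorem}\label{thm:spec}
The walk $P$ is reversible with respect to $\pi$, and $P\succeq0$. On functions of mean zero there are explicit operators $0=\Gamma_0\preceq\Gamma_1\preceq\dots\preceq\Gamma_{n-1}=I$, where $\Gamma_k$ has rank at most $(2m^2)^k$, such that
\[
I-P\ \succeq\ \frac{k+1}{2Q}\,(I-\Gamma_k).
\]
\end{theorem}

The case $k=0$ gives a spectral gap of $1/(2Q)$, which is attained by two parallel edges of equal weight with $q=\ell$. Earlier bounds on the gap of this walk lose logarithmic factors~\cite{ALV22,HTS26}. Bounds on the number of large eigenvalues of down-up walks appear in~\cite{KO18,ALOV19}. For our purposes it matters that the operators $\Gamma_k$ can be computed and have bounded kernels. The proof, in Section~\ref{sec:spec}, uses the exterior algebra description of determinantal measures~\cite{Lyo03}.

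\subsection{Estimating Transition Densities}

\begin{theorem}\label{thm:density}
There is an absolute constant $\theta$ with the following property. Consider a connected multigraph with $m\ge2$ edges, weight ratio $\beta$ and overestimates $q$, and let $M=2^L\ge\theta\beta m^4$ with $L$ an integer. There is an explicit $t=O(QL\log m)$ such that, given any two spanning trees $x,y$, we can generate in expected time $O(L)$ a random number $X$ with
\[
|X|\le\frac1M\quad\text{always},\qquad\qquad \E X=\frac{P^t(x,y)}{\pi(y)}-1 .
\]
\end{theorem}

This is our main technical result, and it is proved in Section~\ref{sec:density}. We expand $P^t$ into rank-one terms by subtracting $\Gamma_0,\Gamma_1,\dots$ at successive times. The schedule resembles the Lebeau--Robbiano method for controlling the heat equation~\cite{LR95}. The later terms are expensive to estimate but very small, so we evaluate them only rarely, as in~\cite{RG15}. Bernoulli factories keep all estimates bounded. Their use in exact sampling goes back to~\cite{AGT92}.

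\subsection{Computing Overestimates}

The usual estimates of $\ell_e$~\cite{SS11} fail with a small probability, and our algorithm cannot tolerate that. We use estimates that are always valid.

\begin{theorem}\label{thm:over}
Given a connected multigraph with $n$ vertices, $m\ge2$ edges and weight ratio $\beta$, we can compute in expected time $O(m+\log\beta)$ numbers $q_e$ that are always overestimates and always satisfy $Q=O(n\log(2\beta)\log^3m)$.
\end{theorem}

The proof is in Section~\ref{sec:over}. It certifies small resistance by short disjoint paths, as in~\cite{KP12,Kou14}, and learns about all edges from a uniform sample, as in~\cite{KKT95,CLMMPS15}.

\section{Notation}

\subsection*{Graphs and Spanning Trees}

Multigraphs have no loops, and loops created by contraction are dropped. The \emph{weight ratio} is $\max_ew_e/\min_ew_e$. We write $R(u,v)$ for effective resistance, with the weights as conductances. The next two facts are standard~\cite{LP16}.

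\begin{fact}\label{fact:marg}
For $e=(u,v)$ we have $\ell_e=w_eR(u,v)$, and $\sum_e\ell_e=n-1$. Conditioning $\pi$ on the presence or absence of $e$ amounts to contracting or deleting $e$. Hence, by Gaussian elimination, we can sample from $\pi$ one edge at a time in $O(mn^3+m^2)$ time.
\end{fact}

\begin{fact}\label{fact:res}
Effective resistance is a metric, and adding edges does not increase it. The conductance $1/R(u,v)$ is the minimum of $\sum_{e=(a,b)}w_e(\phi_a-\phi_b)^2$ over $\phi:V\to[0,1]$ with $\phi_u=1$ and $\phi_v=0$. If $u$ and $v$ are joined by $j$ edge-disjoint paths, each with at most $D$ unit-weight edges, then $R(u,v)\le D/j$.
\end{fact}

For functions on spanning trees, $\ip fg=\sum_T\pi(T)f(T)g(T)$ and $\|f\|^2=\ip ff$. We write $L^2_0$ for the functions of mean zero, and $fg^*$ for the operator $h\mapsto\ip ghf$. Norms of vectors are Euclidean.

\subsection*{Estimators}

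\begin{definition}
An \emph{$(R,c)$-estimator} for a number or vector $x$ is a randomized procedure with expected running time at most $c$, whose output $X$ satisfies $\E X=x$ and always satisfies $\|X\|\le R$. We call $R$ its \emph{range}. Different calls use independent randomness.
\end{definition}

When the number of calls is a stopping time, we bound their total expected time by Wald's identity.

\begin{fact}[Huber~\cite{Hub16}, Theorem 1 with $\epsilon=1/2$]\label{fact:huber}
Given $C\ge2$ and a coin of unknown bias $p\le1/(2C)$, we can flip a coin of bias exactly $Cp$ using an expected $O(C)$ flips and arithmetic operations.
\end{fact}

\section{Algorithm for Sampling Spanning Trees}\label{sec:alg}

We first give an algorithm whose running time depends on the weight ratio. We then remove this dependence.

\subsection{Bounded Weight Ratio}

\begin{algorithm}[\textsc{SampleBounded}]\label{alg:bounded}
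The input is a connected multigraph. If it has only one edge, return that edge.
\begin{enumerate}
\item Compute overestimates by Theorem~\ref{thm:over}. Let $M$ be the least power of two that is at least $\theta\beta m^4$, let $\eta=1/M$, and let $t$ be as in Theorem~\ref{thm:density}. Fix any spanning tree $x$.
\item With probability $1-\eta$, run $t$ steps of $P$ from $x$ and return the result.
\item Otherwise, repeat the following until a tree is returned. Draw $y\sim\pi$ using Fact~\ref{fact:marg}. Draw $X$ for the pair $x,y$ using Theorem~\ref{thm:density}. Return $y$ with probability $\frac12\big(1-\frac{1-\eta}{\eta}X\big)$.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:bounded}
\textsc{SampleBounded} is exact. For $m\ge2$ its expected running time is
\[
O\big(m+\min\{m,\ n\log(2\beta)\log^3m\}\cdot\log(\beta m)\log^2m\big).
\]
\end{lemma}

\begin{proof}
Condition on $q$, and put $h(y)=P^t(x,y)/\pi(y)$. Since $|X|\le\eta$, the probability in Step 3 lies in $[0,1]$. Since $h-1$ has mean zero, each trial succeeds with probability exactly $1/2$. So Step 3 returns $y$ with probability $\pi(y)\big(1-\frac{1-\eta}\eta(h(y)-1)\big)$. The algorithm therefore returns $y$ with probability
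\[
(1-\eta)\pi(y)h(y)+\eta\pi(y)-(1-\eta)\pi(y)(h(y)-1)=\pi(y).
\]

A trial takes expected time $O(m^4+L)=O(M)$, so Step 3 contributes $O(1)$ to the expected running time. A step of the walk takes amortized time $O(\log m)$, as in~\cite{ALOVV21}. The added edge is found by binary search in the prefix sums of $q$. The removed edge is found with a link-cut tree~\cite{ST83} that maintains path sums of the values $q_e/w_e$. Step 2 thus takes $O(m+QL\log^2m)$ time. Finally, $Q\le m$, and $Q$ also obeys the bound of Theorem~\ref{thm:over}.
\end{proof}

\subsection{Arbitrary Weights}

Let $\Lambda=n^8$, and let $T^*$ be a maximum-weight spanning tree. For an edge $e$, let $b_e\ge w_e$ be the least weight on the path of $T^*$ between its ends. We \emph{discard} $e$ if $w_e<b_e/\Lambda$, and let $G_0$ be the graph of the remaining edges. It contains $T^*$.

Let $\sigma_1$ be the largest weight in $T^*$, and let $\sigma_{i+1}$ be the largest weight in $T^*$ that is at most $\sigma_i/\Lambda$, for as long as one exists. Partition the edges of $G_0$ into groups $E_i$, and define windows $A_i$, by
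\[
E_i=\{e:\sigma_i/\Lambda<b_e\le\sigma_i\},\qquad
A_i=\bigcup\{E_j: j\ge i,\ \sigma_j>\sigma_i/\Lambda^3\}.
\]
The weights in $E_i$ lie in $(\sigma_i/\Lambda^2,\sigma_i]$. Hence:
\begin{enumerate}
\item[(a)] $A_i\subseteq E_i\cup E_{i+1}\cup E_{i+2}$, and $A_i$ has weight ratio at most $\Lambda^5$;
\item[(b)] if $e\in E_i$, and $e'$ lies in a later group but not in $A_i$, then $w_{e'}<w_e/\Lambda$.
\end{enumerate}

The procedure \textsc{ByScale} runs in rounds $i=1,2,\dots$. In round $i$, let $H_i$ be the multigraph formed by $A_i$ after contracting all edges accepted so far, with isolated vertices dropped. Run \textsc{SampleBounded} on each component of $H_i$. Accept the sampled edges that lie in $E_i$, and reject the rest of $E_i$. Let $\widetilde\pi$ be the law of the final set of accepted edges.

\begin{algorithm}[\textsc{SampleTree}]\label{alg:main}
Form the groups $E_i$, and let $\eta=n^{-5}$.
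\begin{enumerate}
\item With probability $1-\eta$, return the output of \textsc{ByScale}.
\item Otherwise, return a sample from $(\pi-(1-\eta)\widetilde\pi)/\eta$.
\end{enumerate}
\end{algorithm}

\subsubsection*{Correctness}

\begin{lemma}\label{lem:dominate}
We have $(1-\eta)\widetilde\pi\le\pi$ pointwise, and Step 2 can be carried out in $O(n^5)$ time.
\end{lemma}

\begin{proof}
Let $\pi_0$ be the tree distribution of $G_0$. A discarded edge has $\ell_e\le nw_e/b_e\le n/\Lambda$, so $(1-mn/\Lambda)\pi_0\le\pi$.

Reveal the edges of $G_0$ one at a time, in order of their groups. Consider an edge $e\in E_i$, and a history of earlier decisions that has positive probability under both $\widetilde\pi$ and $\pi_0$. Let $\widetilde\ell$ and $\ell$ be the conditional probabilities of accepting $e$ under these two laws. If $e$ closes a cycle with accepted edges, both are zero. Otherwise, by Fact~\ref{fact:marg} and Lemma~\ref{lem:bounded}, they are $w_e$ times the resistance across $e$ in the current minors of $H_i$ and of $G_0$, respectively.

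By (b), the second minor is obtained from the first by adding edges of total weight at most $mw_e/\Lambda$. Fact~\ref{fact:res} gives $1/\widetilde\ell\le1/\ell\le1/\widetilde\ell+m/\Lambda$, and so
\[
\widetilde\ell\le(1+m/\Lambda)\,\ell,\qquad 1-\widetilde\ell\le1-\ell .
\]
By induction, every history possible under $\widetilde\pi$ is possible under $\pi_0$. Such a history has fewer than $n$ acceptances, so $\widetilde\pi\le(1+m/\Lambda)^n\pi_0$. Altogether $(1-2mn/\Lambda)\widetilde\pi\le\pi$, and $2mn/\Lambda\le\eta$.

For Step 2, put the discarded edges first in the order. The probability of a history under each of $\pi$ and $\widetilde\pi$ can be updated with one resistance computation per edge. This also gives its probability under $(\pi-(1-\eta)\widetilde\pi)/\eta$. We can therefore sample from this distribution one edge at a time, in $O(mn^3)$ time.
\end{proof}

\subsubsection*{Runtime Analysis}

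\begin{lemma}\label{lem:rank}
Let $r_i$ be the number of edges in a spanning forest of $H_i$. Then $\E\sum_ir_i=O(n)$.
\end{lemma}

\begin{proof}
Call a tree $T$ \emph{bad} if, for some $e\notin T$, the path of $T$ between the ends of $e$ contains an edge $e'$ with $w_{e'}<w_e/\Lambda$. For fixed $e$ and $e'$, the map $T\mapsto T+e-e'$ is injective on such trees and multiplies their weight by more than $\Lambda$. Bad trees thus have probability at most $m^2/\Lambda$ under $\pi$, and at most twice that under $\widetilde\pi$. Since $\sum_ir_i\le3m$ always, they contribute $O(1)$ to the expectation.

Suppose the output $T$ is not bad. Let $\rho_j$ be the size of a spanning forest of $E_1\cup\dots\cup E_j$, with $\rho_j=0$ for $j\le0$. Every edge of $E_1\cup\dots\cup E_{i-3}$ has weight above $\Lambda\sigma_i$. Its ends are therefore joined in $T$ by edges of weight above $\sigma_i$, and these were accepted before round $i$. So at least $\rho_{i-3}$ edges are contracted in $H_i$. By (a), $r_i\le\rho_{i+2}-\rho_{i-3}$, and these bounds sum to at most $5n$.
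\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:dominate}, the algorithm is exact and Step 2 contributes $O(1)$ to the expected time.

We find $T^*$ in $O(m+n\log n)$ time~\cite{FT87} and sort its edges. Each $b_e$, and with it the group of $e$, is then given by one lowest common ancestor query in the merge tree of Kruskal's algorithm on $T^*$. These queries take constant time~\cite{HT84}. We maintain the contractions by relabeling the smaller side of each merge, in $O(n\log n)$ total time. Then $H_i$ can be built in $O(|A_i|)$ time, and $\sum_i|A_i|\le3m$.

By (a) and Lemma~\ref{lem:bounded}, round $i$ takes expected time $O(|A_i|+\min\{|A_i|,r_i\log^4n\}\log^3n)$, conditional on the earlier rounds. Summing over $i$ and applying Lemma~\ref{lem:rank} gives the theorem.
\end{proof}

\section{The Spectrum of the Up-Down Walk}\label{sec:spec}

In this section we prove Theorem~\ref{thm:spec}. Throughout, $r=n-1$.

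\subsection{Preliminaries}

Let $B\in\R^{E\times r}$ be the signed incidence matrix with one vertex deleted. Let $W$ be the diagonal matrix of weights, and let $\cL=B^\top WB$. The orthogonal projection onto the column space of $W^{1/2}B$ is $K=W^{1/2}B\cL^{-1}B^\top W^{1/2}$, and $K_{ee}=\ell_e$. Using Gram--Schmidt, fix an $m\times m$ orthogonal matrix $\Psi$ with columns $\psi_1,\dots,\psi_m$, the first $r$ of which span this column space.

For an $r$-set $T\subseteq E$, put $a_T=\det\Psi_{T,[r]}$. This is a constant multiple of $\det(W^{1/2}B)_{T,[r]}$, and $\sum_Ta_T^2=1$ by Cauchy--Binet. Hence $a_T^2=\pi(T)$ if $T$ is a spanning tree, and $a_T=0$ otherwise.

\begin{definition}[Features]
The \emph{degree} of an $r$-set $S\subseteq[m]$ is $\deg S=|S\setminus[r]|$. Its \emph{feature} is the function $\varphi_S(T)=\det\Psi_{T,S}/a_T$ on spanning trees. We set
\[
\cS_k=\{S:1\le\deg S\le k\},\qquad \Phi_kf=(\ip{\varphi_S}f)_{S\in\cS_k},\qquad
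\Gamma_k=\Phi_k^*\Phi_k=\sum_{S\in\cS_k}\varphi_S\varphi_S^* .
\]
\end{definition}

The exterior power $\bigwedge^r\R^E$ has two orthonormal bases: the wedges $\delta_T$ of the standard basis vectors $\delta_e$, and the wedges $\psi_S$ of the columns of $\Psi$. They satisfy $\ip{\delta_T}{\psi_S}=\det\Psi_{T,S}$. The map
\[
f\ \longmapsto\ \xi_f=\sum_Tf(T)\,a_T\,\delta_T
\]
is an isometry, with $\ip{\psi_S}{\xi_f}=\ip{\varphi_S}f$ and $\xi_1=\psi_{[r]}$. It follows that $\|\varphi_S\|\le1$, that features of positive degree have mean zero, and that
\begin{equation}\label{eq:parseval}
\|f\|^2=\sum_S\ip{\varphi_S}f^2 .
\end{equation}
Thus $\|\Phi_k\|\le1$, and $0=\Gamma_0\preceq\dots\preceq\Gamma_r=I$ on $L_0^2$.

\begin{lemma}\label{lem:features}
We have $|\cS_k|\le(2m^2)^k$, and $\sum_{S\in\cS_k}\varphi_S(T)^2\le(2\beta m^2)^k$ for every spanning tree $T$.
\end{lemma}

\begin{proof}
At most $m^{2j}$ sets have degree $j$, which gives the first bound. Let $K_T$ be the principal submatrix of $K$ on $T$. By Cauchy--Binet,
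\[
\sum_Sz^{\deg S}\varphi_S(T)^2=\frac{\det(K_T+z(I-K_T))}{\det K_T}=\det\big(I+z(K_T^{-1}-I)\big).
\]
Since $0\preceq K_T^{-1}-I\preceq K_T^{-1}$, the coefficient of $z^j$ is at most $(\tr K_T^{-1})^j$. Let $\cL_T$ and $R_T$ be the reduced Laplacian and the resistance of the tree $T$ alone. Then
\[
\tr K_T^{-1}=\tr(\cL_T^{-1}\cL)=\sum_{e=(u,v)}w_eR_T(u,v)\le\beta m^2 .
\]
Summing over $1\le j\le k$ gives the second bound.
\end{proof}

\subsection{The Spectral Inequality}

Let $U$ be a spanning tree together with one more edge, and let $C(U)$ be its cycle. For $e\in C(U)$, put $\omega_U(e)=q_e\pi(U-e)$, which is proportional to $q_e/w_e$. Let $\omega_U=\sum_e\omega_U(e)$. For distinct $e,e'\in C(U)$,
\[
Q\,\pi(U-e)P(U-e,U-e')=\omega_U(e)\,\omega_U(e')/\omega_U,
\]
so $P$ is reversible. Given a function $f$, let $c_U=\sum_e\omega_U(e)f(U-e)/\omega_U$. Then
\[
Q\ip f{Pf}=\sum_T\pi(T)f(T)^2\sum_{e\in T}q_e+\sum_U\omega_Uc_U^2\ \ge\ 0,
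\]
so $P\succeq0$. Subtracting this from $Q\|f\|^2$ gives
\begin{equation}\label{eq:dirichlet}
\mathcal E:=Q\ip f{(I-P)f}=\sum_U\sum_{e\in C(U)}q_e\,a_{U-e}^2\,(f(U-e)-c_U)^2 .
\end{equation}

\begin{lemma}\label{lem:number}
Let $\nu=\sum_S\deg(S)\ip{\varphi_S}f^2$. Then $\mathcal E\ge\nu/2$.
\end{lemma}

\begin{proof}
Write $\xi=\xi_f$, and let $\X_v$ be the operator $\zeta\mapsto v\wedge\zeta$ on the exterior algebra. We use the standard identities $\X_v^2=0$ and $\X_u^*\X_v+\X_v\X_u^*=\ip uvI$, which imply $\|\X_v\|\le\|v\|$.

The operator $\X_{\psi_i}\X_{\psi_i}^*$ projects onto the span of the $\psi_S$ with $i\in S$, and $\X_{\psi_i}^*\X_{\psi_i}$ onto the span of those with $i\notin S$. Since $\deg S=|S\setminus[r]|=|[r]\setminus S|$,
\[
\nu=\sum_{i\le r}\|\X_{\psi_i}\xi\|^2=\sum_{i>r}\|\X_{\psi_i}^*\xi\|^2 .
\]
Put $v_e=K\delta_e$ and $u_e=\delta_e-v_e$, so that $\|v_e\|^2=\ell_e$ and $\ip{u_e}{v_e}=0$. We have $\sum_ev_ev_e^\top=K$ and $\sum_eu_eu_e^\top=I-K$. As $\X_v$ is linear in $v$, it follows that
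\begin{equation}\label{eq:nu}
\nu=\sum_e\|\X_{v_e}\xi\|^2=\sum_e\|\X_{u_e}^*\xi\|^2 .
\end{equation}

If an $(r+1)$-set $U$ contains no spanning tree, then $\ip{\delta_U}{\X_v\xi}=0$. For the other $U$, and for $v$ in the range of $K$, we have $\ip{\delta_U}{\X_v\xi}=\ip v{z_U}$, where
\[
z_U=\sum_{e\in C(U)}\pm\,a_{U-e}\,f(U-e)\,v_e
\]
and the signs do not depend on $f$. Taking $v=\psi_1,\dots,\psi_r$ shows that $\sum_U\|z_U\|^2=\nu$. For constant $f$ we have $\nu=0$, so every $z_U$ vanishes. We may therefore replace $f(U-e)$ by $f(U-e)-c_U$ in the formula for $z_U$. By Cauchy--Schwarz and~\eqref{eq:dirichlet},
\begin{equation}\label{eq:cs}
\nu=\sum_U\sum_{e\in C(U)}\pm\,a_{U-e}(f(U-e)-c_U)\ip{v_e}{z_U}
\le\sqrt{\mathcal E}\,\Big(\sum_e\frac1{q_e}\sum_{U\ni e}\ip{v_e}{z_U}^2\Big)^{1/2}.
\end{equation}

The inner sum on the right equals $\|\X_{\delta_e}^*\X_{v_e}\xi\|^2$. Because $\ip{u_e}{v_e}=0$,
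\[
\X_{\delta_e}^*\X_{v_e}\xi=\X_{v_e}^*\X_{v_e}\xi-\X_{v_e}\X_{u_e}^*\xi .
\]
The two terms are orthogonal, since $\X_{v_e}^2=0$. So the inner sum is at most $\ell_e(\|\X_{v_e}\xi\|^2+\|\X_{u_e}^*\xi\|^2)$. Using $\ell_e\le q_e$ and~\eqref{eq:nu}, inequality~\eqref{eq:cs} becomes $\nu\le\sqrt{2\mathcal E\nu}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spec}]
Only the displayed inequality remains to be proved. For $f\in L_0^2$, equation~\eqref{eq:parseval} gives
\[
\nu\ge(k+1)\sum_{\deg S>k}\ip{\varphi_S}f^2=(k+1)\ip f{(I-\Gamma_k)f}.
\]
Now apply Lemma~\ref{lem:number}.
\end{proof}

\section{Transition Density Estimation}\label{sec:density}

In this section we prove Theorem~\ref{thm:density}. We first give three general lemmas about estimators. We then expand $P^t$ into terms to which they apply.

\subsection{Reducing the Range of an Estimator}

\begin{lemma}\label{lem:sparse}
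Suppose that a number $x$ has an $(R,c)$-estimator, with $c\ge1$, whose output satisfies $\E|X|\le\mu\le R/4$. Then $x$ has a $(2\mu,O(cR/\mu))$-estimator.
\end{lemma}

\begin{proof}
Write $X=X_+-X_-$ for the positive and negative parts. One call yields a coin of bias $\E X_+/R\le\mu/R$. Fact~\ref{fact:huber} with $C=R/(2\mu)$ turns it into a coin of bias $\E X_+/(2\mu)$. Do the same for $X_-$, and return $2\mu$ times the difference of the two flips.
\end{proof}

\begin{lemma}\label{lem:vector}
Suppose that $x\in\R^d$ has an $(R,c)$-estimator with $c\ge d$, and that $\|x\|\le\delta\le R$ for a known $\delta$. Then $x$ has a $(3\delta,O(c\,d^3(R/\delta)^4))$-estimator.
\end{lemma}

\begin{proof}
Scale so that $\delta=1$. Let $\bar X$ be the average of $j=\lceil4dR^3\rceil$ calls. Put $X'=\bar X\one[\|\bar X\|\le2]$ and $X''=\bar X-X'$. By Chebyshev's inequality, $\E\|X''\|\le R\cdot R^2/j\le1/(4d)$. So Lemma~\ref{lem:sparse} gives a $(1/(2d),O(jcRd))$-estimator for each coordinate of $\E X''$. Return $X'$ plus the vector of these $d$ estimates.
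\end{proof}

The next lemma explains the shape of our expansion. Roughly speaking, it costs $\epsilon^{-2}$ calls to estimate one small quantity with range $\epsilon$. A product of three such quantities then has range $\epsilon^3$ at the same cost. It is enough to evaluate the product with probability $\epsilon^2$, which takes constant expected time and still leaves a small range. Some care is needed because two of our three factors are small only in mean square.

\begin{lemma}\label{lem:triple}
Let $N\ge32$ be an integer, let $A,C$ be numbers, and let $u_1,u_2$ be functions on spanning trees. Suppose that $A$, $C$ and every value $u_i(z)$ have $(N,N)$-estimators, and that we can sample from $\pi$ in time $N$. If $|C|,\|u_1\|,\|u_2\|\le N^{-130}$, then $A\ip{u_1}{u_2}C$ has a $(7/N,O(1))$-estimator.
\end{lemma}

\begin{proof}
Draw $z\sim\pi$, and let $X_i$ be the average of $N^{45}$ estimates of $u_i(z)$. Then $Y=X_1X_2$ is an $(N^2,O(N^{46}))$-estimator for $\ip{u_1}{u_2}$. Let $Y'=Y\one[\max_i|X_i|\le N^{-20}]$ and $Y''=Y-Y'$. The inequalities of Markov and Hoeffding give
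\begin{align*}
\Pr[|X_i|>N^{-20}]&\le\Pr[|u_i(z)|>\tfrac12N^{-20}]+\Pr[|X_i-u_i(z)|>\tfrac12N^{-20}]\\
&\le4N^{-220}+2e^{-N^3/8}.
\end{align*}
Hence $\E|Y''|\le N^{-200}$. By Lemma~\ref{lem:sparse}, $\E Y''$ has a $(2N^{-200},O(N^{248}))$-estimator. By Lemma~\ref{lem:vector}, $C$ has a $(3\delta,O(N^5\delta^{-4}))$-estimator for each $\delta\in[N^{-130},1]$. Multiplying independent estimates, we obtain:
\begin{itemize}
\item a $(3N^{-49},O(N^{46}))$-estimator for $A\cdot\E Y'\cdot C$, using $|Y'|\le N^{-40}$ and $\delta=N^{-10}$;
\item a $(6N^{-249},O(N^{248}))$-estimator for $A\cdot\E Y''\cdot C$, using $\delta=N^{-50}$.
\end{itemize}
Run the first with probability $N^{-46}$ and the second with probability $N^{-248}$. Divide each output by the probability of running it, and count an estimator that is not run as $0$. The sum is unbiased, has range at most $3N^{-3}+6N^{-1}\le7/N$, and takes constant expected time.
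\end{proof}

\subsection{A Low-Rank Expansion of the Walk}

All operators in this subsection act on $L^2_0$. The constant $\theta\ge8$ will be fixed at the end of the proof. Note that $L\ge6$. For $b=1,\dots,Lr$, define
\[
k_b=\lfloor b/L\rfloor,\qquad \tau_b=\Big\lceil\frac{\theta Q}{k_b+1}\Big\rceil,\qquad
F_b=P^{\tau_b}\Gamma_{k_b}P^{\tau_b},\qquad Z_b=P^{2\tau_b}-F_b .
\]
Then $F_b=0$ for $b<L$, and $Z_{Lr}=0$. Since $M^{k_b}\le2^b$, Lemma~\ref{lem:features} gives
\begin{equation}\label{eq:size}
|\cS_{k_b}|\le2^b\qquad\text{and}\qquad\sum_{S\in\cS_{k_b}}\varphi_S(T)^2\le2^b\quad\text{for every }T.
\end{equation}
Put $Z_{\le b}=Z_b\cdots Z_1$, with $Z_{\le0}=I$. Put $s_b=2\sum_{c>b}\tau_c$ and $s=s_0$. The number of steps in Theorem~\ref{thm:density} is
\[
t=6s\le12L\sum_{k=0}^r\Big(\frac{\theta Q}{k+1}+1\Big)=O(QL\log m),
\]
where we used $r\le Q$.

\begin{lemma}\label{lem:block}
For every $b$, the operator $Z_b$ is self-adjoint and $\|Z_b\|\le1/\theta$.
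\end{lemma}

\begin{proof}
Write $k=k_b$ and $\tau=\tau_b$. By Theorem~\ref{thm:spec},
\[
0\preceq Z_b=P^\tau(I-\Gamma_k)P^\tau\preceq\frac{2Q}{k+1}P^{2\tau}(I-P).
\]
The spectrum of $P$ lies in $[0,1]$, where $\lambda^{2\tau}(1-\lambda)\le1/(2\tau)$.
\end{proof}

\begin{lemma}\label{lem:smooth}
For $f\in L_0^2$ we have $\|P^sf\|_\infty\le\|f\|$.
\end{lemma}

\begin{proof}
We have $P^{s_{b-1}}Z_{\le b-1}-P^{s_b}Z_{\le b}=P^{s_b}F_bZ_{\le b-1}$. Summing over $b$ and using $Z_{Lr}=0$ gives
\[
P^s=\sum_{b\ge L}P^{s_b}F_bZ_{\le b-1}.
\]
By~\eqref{eq:size}, $\|\Gamma_{k_b}g\|_\infty\le2^{b/2}\|g\|$. Powers of $P$ are contractions in both norms. Hence $\|P^sf\|_\infty\le\sum_{b\ge L}2^{b/2}\theta^{1-b}\|f\|\le\|f\|$.
\end{proof}

\begin{lemma}\label{lem:expand}
There is an explicit expansion $P^{2s}=\sum_\alpha f_\alpha g_\alpha^*$, in which each index $\alpha$ has a \emph{height} $b\in[L,Lr]$, and at most $2^{b+1}$ indices have height $b$. If $\alpha$ has height $b$, then each of $f_\alpha$ and $g_\alpha$ has the form
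\[
Z_1Z_2\cdots Z_c\,P^a\varphi_S,\qquad c\in\{b-1,b\},\quad a\le2s,\quad S\in\cS_{k_b}.
\]
In particular, both have norm at most $\theta^{1-b}$.
\end{lemma}

\begin{proof}
Let $\Delta_b=Z_{\le b}^*P^{2s_b}Z_{\le b}$, so that $\Delta_0=P^{2s}$ and $\Delta_{Lr}=0$. Since $P^{2\tau_b}=F_b+Z_b$,
\begin{align*}
\Delta_{b-1}-\Delta_b
&=Z_{\le b-1}^*\big(P^{2\tau_b}P^{2s_b}P^{2\tau_b}-Z_bP^{2s_b}Z_b\big)Z_{\le b-1}\\
&=Z_{\le b-1}^*F_bP^{2s_b+2\tau_b}Z_{\le b-1}+Z_{\le b}^*P^{2s_b}F_bZ_{\le b-1}.
\end{align*}
Substitute $F_b=\sum_{S\in\cS_{k_b}}(P^{\tau_b}\varphi_S)(P^{\tau_b}\varphi_S)^*$ and sum over $b$. The count follows from~\eqref{eq:size}, and the norm bound from Lemma~\ref{lem:block}.
\end{proof}

\subsection{Estimating the Terms}

For $L\le b\le Lr$, a \emph{word of height $b$} is a function $P^{a'}Z_{c_1}\cdots Z_{c_j}P^a\varphi_S$ with $j\le2b$, all $c_i\le b$, $a,a'\le t$ and $S\in\cS_{k_b}$.

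\begin{lemma}\label{lem:word}
The value of a word of height $b$ at any given tree has a $(2^{O(b)},2^{O(b)})$-estimator. The implied constants do not depend on $\theta$.
\end{lemma}

\begin{proof}
Write $\Phi=\Phi_{k_b}$ and $\varphi(T)=(\varphi_S(T))_{S\in\cS_{k_b}}$, so that $(\Phi^*v)(T)=\ip{\varphi(T)}v$. The quantities $\theta,m,Q,L$ are at most $M\le2^b$, and so $t=2^{O(b)}$. In time $2^{O(b)}$ we can therefore sample from $\pi$, run the walk for $O(bt)$ steps, and compute $\Psi$ and $\varphi(T)$.

Replace each factor $Z_c$ independently by $2P^{2\tau_c}$ or $-2F_c$, with equal probability. This preserves the expectation. Now $\varphi_S=\Phi^*e_S$ for a standard basis vector $e_S$. Also $\Gamma_k=\Phi^*I_k\Phi$ for $k\le k_b$, where $I_k$ is the projection onto the coordinates in $\cS_k$. So the resulting function has the form
\[
\pm2^j\,P^{a_0}\Phi^*H_1\cdots H_i\,e_S,\qquad i\le j,
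\]
where each $H_l$ is a matrix of the form $I_k\Phi P^{a_l}\Phi^*$. In particular $\|H_l\|\le1$.

Suppose we hold a vector $v\ne0$. Draw $T\sim\pi$, and run $a_l$ steps of the walk from $T$ to reach $T'$. The vector $\ip{\varphi(T')}v\,I_k\varphi(T)$ has mean $H_lv$, and by~\eqref{eq:size} its norm is at most $2^b\|v\|$. Lemma~\ref{lem:vector} with $\delta=\|v\|$ turns this into a $(3\|v\|,2^{O(b)})$-estimator for $H_lv$. For $v=0$ we simply return $0$.

Starting from $e_S$, apply these estimators for $l=i,\dots,1$ in turn. This produces a vector $v$ with mean $H_1\cdots H_ie_S$ and $\|v\|\le3^i$. Finally, run $a_0$ steps from the given tree to reach $T'$, and return $\pm2^j\ip{\varphi(T')}v$. The output is unbiased, and its absolute value is at most $6^{2b}2^{b/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $d_x=\one_x/\pi(x)-1\in L_0^2$. Then $\ip{d_x}f=f(x)$ for all $f\in L^2_0$, and $\ip{d_x}{P^td_y}=P^t(x,y)/\pi(y)-1$. Write $P^t=P^sP^{2s}P^{2s}P^s$ and apply Lemma~\ref{lem:expand} to both middle factors. This gives
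\begin{equation}\label{eq:sum}
\frac{P^t(x,y)}{\pi(y)}-1=\sum_{\alpha,\alpha'}(P^sf_\alpha)(x)\cdot\ip{g_\alpha}{f_{\alpha'}}\cdot(P^sg_{\alpha'})(y).
\end{equation}
Define the height of a term to be the larger of the heights of $\alpha$ and $\alpha'$. At most $2^{2b+4}$ terms have height $b$. We name them by strings of $2b+4$ bits, with unused strings standing for zero terms. A string can be decoded by enumeration in time $2^{O(b)}$.

Consider a term of height $b$. We assume that $\alpha'$ has height $b$, the other case being symmetric. Write $f_{\alpha'}=Z_1\cdots Z_cP^a\varphi_S$, let $j=\lfloor b/2\rfloor$, and put
\[
A=(P^sf_\alpha)(x),\quad u_1=Z_j\cdots Z_1g_\alpha,\quad u_2=Z_{j+1}\cdots Z_cP^a\varphi_S,\quad C=(P^sg_{\alpha'})(y).
\]
The term equals $A\ip{u_1}{u_2}C$. Since $b\ge6$, both $j$ and $c-j$ are at least $b/3$. Lemmas~\ref{lem:block}, \ref{lem:smooth} and~\ref{lem:expand} then give
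\[
|C|,\ \|u_1\|,\ \|u_2\|\ \le\ \theta^{-b/3}.
\]

Each of $A$, $C$, $u_1(z)$ and $u_2(z)$ is a value of a word of height $b$. By Lemma~\ref{lem:word}, there is an integer $\kappa\ge5$, independent of $\theta$, such that they all have $(N,N)$-estimators with $N=2^{\kappa b}$. We take $\kappa$ large enough that time $N$ also covers decoding the string in each call, and sampling from $\pi$. Now fix $\theta=2^{390\kappa}$, so that $\theta^{-b/3}=N^{-130}$. By Lemma~\ref{lem:triple}, the term has an estimator of range $7\cdot2^{-5b}$ that takes constant expected time, given $N$.

To estimate~\eqref{eq:sum}, choose $b\ge L$ with probability $2^{L-b-1}$, and return $0$ if $b>Lr$. Otherwise choose a uniform string of $2b+4$ bits, estimate the term it names, and multiply by $2^{b+1-L}\cdot2^{2b+4}$. The result is unbiased. Its absolute value is at most $224\cdot2^{-2b}\cdot2^{-L}\le1/M$. The expected running time is $O(\E b)=O(L)$.
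\end{proof}

\section{Computing Overestimates}\label{sec:over}

It remains to prove Theorem~\ref{thm:over}. We use the classical ball-growing procedure.

\begin{fact}[\cite{Awe85}]\label{fact:ball}
Fix a constant $\gamma>0$. Given an unweighted multigraph with $n$ vertices and $g$ edges, we can in $O(n+g)$ time partition the vertices into clusters, each spanned by a tree of depth $O(\log(g+2))$, so that at most $\gamma g/4$ edges join different clusters.
\end{fact}

\begin{lemma}\label{lem:cluster}
There is a constant $C$ with the following property. Let $(V,F)$ be an unweighted multigraph with $n$ vertices and $\mu\ge2Cn$ edges. In expected time $O(\mu)$ we can find at least half of the edges of $F$, each of which is guaranteed to have resistance $O(n\log^2\mu/\mu)$ between its ends.
\end{lemma}

\begin{proof}
Let $\gamma=1/100$, $J=\lfloor\mu/(Cn)\rfloor-1\ge1$ and $p=1/(J+1)$. One attempt proceeds as follows.
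\begin{enumerate}
\item Put each edge independently into one of the blocks $F_0,\dots,F_J$, uniformly at random.
\item For $j=1,\dots,J$, apply Fact~\ref{fact:ball} to $(V,F_j)$, obtaining a partition $\cP_j$.
\item Call an edge of $F_0$ \emph{safe} if its ends share a cluster in at least $J/2$ of these partitions.
\item Apply Fact~\ref{fact:ball} to the safe edges, obtaining a partition $\cP$. If at least half of $F$ lies inside clusters of $\cP$, return those edges.
\end{enumerate}
An attempt takes expected time $O(\mu+Jn+J\,\E|F_0|)=O(\mu)$. The ends of a safe edge are joined by at least $J/2$ edge-disjoint paths of length $O(\log\mu)$. Two vertices in a cluster of $\cP$ are joined by a path of $O(\log\mu)$ safe edges. By Fact~\ref{fact:res}, the resistance between them is $O(\log^2\mu/J)$, whatever the random choices were. It remains to show that an attempt succeeds with constant probability.

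Say that a forest \emph{cuts} an edge if the ends of the edge lie in different components of the forest. Call $F_j$ \emph{typical} if $|F_j|\le2p\mu$ and the following holds: every forest contained in $F_j$ that cuts $x\mu$ edges of $F$, with $x\ge\gamma$, cuts more than $xp\mu/2$ edges of $F_j$.

A fixed forest with $i$ edges lies in $F_j$ with probability $p^i$. This event is independent of the blocks of the edges that the forest cuts. Put $\lambda=p\mu/n\ge C$. By Chernoff bounds, $F_j$ fails to be typical with probability at most
\[
e^{-p\mu/3}+\sum_{i\le n}\binom\mu ip^ie^{-\gamma p\mu/8}\le e^{-\lambda n/3}+\big(e\lambda\,e^{-\gamma\lambda/8}\big)^n\le\gamma,
\]
provided $C$ is large enough.

Let $j\ge1$. If $F_j$ is typical, then $\cP_j$ cuts at most $\gamma p\mu/2$ edges of $F_j$, and hence fewer than $\gamma\mu$ edges of $F$. So $\cP_j$ cuts at most $2\gamma\mu$ edges of $F$ in expectation. Given $F_j$, each other edge lies in $F_0$ with probability at most $2p$. So $\cP_j$ cuts at most $4\gamma p\mu$ edges of $F_0$ in expectation. An unsafe edge is cut by more than $J/2$ partitions, so the expected number of unsafe edges is at most $8\gamma p\mu$.

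With probability at least $1/2-\gamma$, therefore, $F_0$ is typical and has at most $16\gamma p\mu$ unsafe edges. In that case $\cP$ cuts at most $17\gamma p\mu$ edges of $F_0$. Its clusters are the components of a forest in $F_0$, so it cuts at most $34\gamma\mu<\mu/2$ edges of $F$. The attempt then succeeds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:over}]
Split the edges into $O(\log(2\beta))$ classes, within each of which the weights differ by a factor of at most $2$. Treat each class separately.

While the class has $\mu\ge2Cn$ unassigned edges, apply Lemma~\ref{lem:cluster} to them with unit weights. By Facts~\ref{fact:marg} and~\ref{fact:res}, each returned edge has $\ell_e\le C'n\log^2\mu/\mu$ for an absolute constant $C'$. Assign it the minimum of this bound and $1$. When fewer than $2Cn$ edges remain, assign each of them $q_e=1$.

Each application adds $O(n\log^2m)$ to $Q$ and at least halves $\mu$. A class therefore contributes $O(n\log^3m)$ to $Q$, and takes expected time linear in its size.
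\end{proof}

\end{document}
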